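\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\red}{\mathrm{red}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Pn}[thm]{Proposition}
\newtheorem{Cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}

\title[Matsusaka's theorem for arbitrary singularities]{Matsusaka's big theorem for section rings with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

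\begin{document}

\begin{abstract}
We prove that polarized projective varieties with a given Hilbert polynomial form a bounded family, in each characteristic and with no condition on the singularities. For normal varieties, the two leading coefficients suffice. In particular, normal $F$-pure section rings of given dimension, degree and characteristic are generated in bounded degrees. The proof restricts to the divisor of a test element of bounded degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be an ample Cartier divisor on a projective variety $X$. Many applications of the Frobenius map to the \emph{section ring} $S=\bigoplus_{m\ge0}H^0(X,mL)$ require enough elements of degree one. For instance, Pande \cite{Pan25} proved that a normal $F$-pure section ring is quasi-Gorenstein exactly when its $F$-pure threshold equals $-\mathrm{a}(S)$, provided that $S$ has a system of parameters of degree one. The same hypothesis, namely that $L$ is globally generated, occurs in the work of Smith \cite{Smi97} and Schwede \cite{Sch14} on adjoint linear systems.

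The hypothesis always holds for some Veronese subring, and one would like to know for which. For smooth complex varieties, Matsusaka's big theorem says that the answer depends only on the Hilbert polynomial. The corresponding problem for singular varieties, studied by Koll\'ar \cite{Kol85} and Matsusaka \cite{Mat86}, is the finiteness question underlying their moduli theory.

\begin{question}\label{question}
Given a polynomial $P$, is there an integer $m$ such that $mL$ is very ample for every projective variety $X$ and ample Cartier divisor $L$ with Hilbert polynomial $P$?
\end{question}

We show that the answer is yes.

\begin{mainthm}
Let $k$ be an algebraically closed field of any characteristic. Consider either of the following classes of pairs $(X,L)$ over $k$, where $L$ is an ample invertible sheaf.
\begin{enumerate}
\item[(a)] $X$ is a normal projective variety of dimension $n$ with $L^n\le d$ and $K_X\cdot L^{n-1}\le\xi$, for given integers $n,d,\xi$.
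\item[(b)] $X$ is a reduced equidimensional projective scheme, and $L$ has a given Hilbert polynomial.
\end{enumerate}
Then the class is a bounded family. In particular, there is an integer $m_0$ such that, for all its members and all $m\ge m_0$, the sheaf $L^{\otimes m}$ is very ample and has no higher cohomology. This integer depends on $k$ only through its characteristic.
\end{mainthm}

For example, normal $n$-folds of bounded volume on which a fixed multiple of $K_X$ or $-K_X$ is an ample Cartier divisor are bounded, whether or not they are log canonical. For section rings we obtain the following.

\begin{Cor}\label{rings}
The section rings in either class are generated in bounded degrees, and a Veronese subring of fixed order is standard graded. This applies to all normal $F$-pure section rings over $k$ with given dimension and bounded $L^n$.
\end{Cor}

The closest earlier results are these:
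\begin{itemize}
\item Matsusaka and Mumford \cite{MM64} treated smooth surfaces, and Matsusaka \cite{Mat72} treated smooth varieties in characteristic zero. Effective versions are due to Siu \cite{Siu93} and, for smooth surfaces in positive characteristic, to Di Cerbo and Fanelli \cite{DCF15}.
\item Koll\'ar and Matsusaka \cite{KM83} proved Riemann--Roch type inequalities for normal varieties in terms of $L^n$ and $K_X\cdot L^{n-1}$. Section~\ref{sec:sections} gives self-contained proofs of the estimates of this kind that we need.
\item Koll\'ar \cite{Kol85} treated singular surfaces, normal threefolds in characteristic zero, and smooth threefolds in positive characteristic.
\item Matsusaka \cite{Mat86} treated varieties with rational singularities in characteristic zero.
\end{itemize}
The point of the Main Theorem is that it allows arbitrary singularities in every dimension. To our knowledge, both parts are new even over $\mathbb C$.

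Our proof of (a) is by induction on dimension. We find an element $c\in S$ of bounded degree such that sections on the scheme $V(c^2)$, once restricted to $V(c)$, extend to $X$. The normalized components of $V(c)$ are bounded by induction. The difficulty is that $V(c^2)$ is neither normal nor reduced. In characteristic $p$ we take $c$ to be a test element, and we glue sections by norms and Frobenius powers, in the spirit of Keel \cite{Kee99}. In characteristic zero, and for (b), we prove an analogue of Grothendieck's boundedness results for subsheaves \cite{Gro61} that is valid on schemes not yet known to be bounded (Proposition~\ref{dominated}).

Part (b) fails for nonreduced schemes, as the square-zero extensions of $\cO_{\PP^1}$ by $\cO(j)\oplus\cO(-j)$ show. Our argument does not give an explicit $m_0$, and it does not show that $m_0$ is independent of $p$.

\section{Preliminaries}

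\begin{notation}
The field $k$ is algebraically closed, and varieties are integral and projective. A \emph{polarized scheme} is a projective scheme with an ample invertible sheaf $L$. We also write $L$ for its pullbacks and for a corresponding divisor. Normalizations are denoted by $\nu\colon Z^\nu\to Z$. We put $\deg Z=L^{\dim Z}\cdot Z$, which is a positive integer for every subvariety $Z$, and extend this linearly to Weil divisors. The dimension and degree of a point are those of its closure. We write $A\preceq B$ if $B-A$ is linearly equivalent to an effective divisor. For a coherent sheaf $\cF$, set
\[
P_\cF(m)=\chi(\cF\otimes L^{\otimes m})=\sum_j\lambda_j(\cF)\,\frac{m^j}{j!}.
\]
If $\dim\cF\le j$, then $\lambda_j(\cF)=\sum_{\dim y=j}\operatorname{length}(\cF_y)\deg y$. On a normal $n$-fold, $\lambda_{n-1}(\cO_X)=-\frac12\deg K_X$.
\end{notation}

\subsection{The Cartier operator and tight closure}

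Suppose that $\operatorname{char}k=p>0$, and write $q=p^e$. On a normal scheme of finite type over $k$, the Cartier operator $C^e\colon F^e_*\omega\to\omega$ satisfies $C^e(f^qw)=fC^e(w)$. The pairing $(f,w)\mapsto C^e(fw)$ is perfect at the generic point. If $z_1,\dots,z_N$ is a separating transcendence basis and $dz=dz_1\wedge\dots\wedge dz_N$, then, in multi-index notation,
\begin{equation}\label{cartier}
C^e(z^{\alpha}dz)=z^{(\alpha+1)/q-1}dz,
\end{equation}
where the right side is read as zero unless the exponent is integral.

The \emph{tight closure} $J^*$ of an ideal $J$ in a domain consists of the $f$ for which there is a $g\ne0$ with $gf^q\in J^{[q]}$ for all $q\gg0$. We use \emph{colon capturing} \cite{HH90}: if $x_1,x_2,x_3$ are part of a homogeneous system of parameters of a finitely generated graded $k$-domain, then $(x_1,x_2):x_3\subset(x_1,x_2)^*$.

\subsection{Bounded families}

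It is convenient to argue with sequences. Fix a nonprincipal ultrafilter on $\mathbb N$. Whenever we speak of boundedness below, each scheme, sheaf, point or number stands for a sequence of these, and assertions are required to hold on a set of indices in the ultrafilter.

A number is \emph{bounded} if its absolute value is at most a constant. A polarized scheme is \emph{bounded} if its terms are fibres of a single polarized family over a $k$-scheme of finite type. Bounded sheaves, subschemes and morphisms are defined likewise. If a quantity is bounded for every sequence of points, it is bounded uniformly over all points.

We use the following standard facts. They come from the Chow and Hilbert schemes, and from spreading out from a geometric generic fibre with Noetherian induction; see \cite{Gro61,Kle71}. Let $(W,L)$ be bounded.
\begin{enumerate}
\item[(B1)] A bounded sheaf $\cG$ has bounded Hilbert polynomial. There is a bounded $m_0$ such that $\cG\otimes L^{\otimes m}$ is globally generated and has no higher cohomology for $m\ge m_0$. If $W$ is integral and $\cG$ is torsion-free, then $\cG\subset(L^{\otimes b})^{\oplus N}$ with $b,N$ bounded.
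\item[(B2)] A reduced closed subscheme of $W$ whose components have bounded total degree is bounded. So is an effective Weil divisor of bounded degree, if $W$ is normal. Considering graphs, a finite morphism of bounded varieties is bounded if it pulls the polarization back to a bounded power of $L$.
\item[(B3)] Products, reductions, irreducible components, normalizations, intersections, powers of ideals, kernels and cokernels preserve boundedness. So do images, preimages and pushforwards under bounded morphisms.
\item[(B4)] A bounded sheaf has a filtration of bounded length in which each quotient is the pushforward of a bounded subsheaf of $L^{\otimes b}$, with $b$ bounded, on the normalization of a bounded subvariety. This is the usual d\'evissage, using conductors.
\item[(B5)] If $\operatorname{char}k=p$ and $W$ is reduced, there is a bounded $q=p^e$ such that $f^q\in\cO_W$ for each local section $f$ of $\nu_*\cO_{W^\nu}$ that is constant on the fibres of $\nu$. Indeed, these sections define a finite universal homeomorphism onto $W$, and a power of Frobenius factors through it \cite[Section 6]{Kol97}.
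\end{enumerate}

\subsection{Weil divisors}

For the rest of this section, $(X,L)$ is a normal polarized variety of dimension $n\ge1$.

\begin{lem}\label{systems}
Let $D$ be a Weil divisor and $\delta=\max\{\deg D,1\}$.
\begin{enumerate}
\item $h^0(D)\le\delta^n+n$.
\item If $|D|$ is nonempty and has no fixed component, then $tL-D$ is big for $t>n\deg D/L^n$.
\item If $G$ is a prime divisor and $tL-G$ is big, then $h^0(D)-h^0(D-G)\le t\delta^{n-1}+n$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $|D|\ne\emptyset$. On the normalized graph of its rational map, let $H$ be the pullback of a hyperplane. Then $H\cdot L^{n-1}\le\deg D$. The sequence $H^j\cdot L^{n-j}$ is log concave, so $H^j\cdot L^{n-j}\le\delta^j$ for $j\ge1$. If the image of $X$ has dimension $j\ge1$, its degree is therefore at most $\delta^j$. A variety of dimension $j$ and degree $g$ spans a projective space of dimension less than $g+j$, which gives (1).

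Part (2) follows from Siu's criterion: a difference $A-B$ of nef divisors is big if $A^n>nA^{n-1}\cdot B$. For this criterion and for log concavity, see \cite[Sections 1.6 and 2.2]{Laz04}, and \cite{Cut15} for arbitrary fields.

In (3) we may assume that $G$ is not a fixed component. If its strict transform $G'$ has image of dimension $j\ge1$, that image has degree at most $H^j\cdot L^{n-1-j}\cdot G'\le tH^j\cdot L^{n-j}\le t\delta^j$. We conclude as in (1).
\end{proof}

For a prime divisor $G$, define the divisor class $D|_G$ on $G^\nu$ by $\cO(D|_G)=(\nu^*\cO_X(D))^{**}$. For a reduced divisor $\Sigma$ and a point $z$ of codimension one in $\Sigma$, let $\delta_z$ be the length of $(\nu_*\cO_{\Sigma^\nu}/\cO_\Sigma)_z$.

\begin{lem}\label{restrict}
Assume $n\ge2$.
\begin{enumerate}
\item $D_1|_G+D_2|_G\preceq(D_1+D_2)|_G$, with equality if $D_2$ is Cartier. If $D$ is effective and does not contain $G$, then $D|_G\succeq0$.
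\item $\cO_X(D)/\cO_X(D-G)$ embeds in $\nu_*\cO(D|_G)$.
\item If $\sum e_iG_i\in|bL|$, then $\sum e_i\deg(D|_{G_i})\le b\deg D$.
\item $K_{G^\nu}\preceq(K_X+G)|_G$. For a reduced divisor $\Sigma=\sum G_i$,
\[
\sum_z\delta_z\deg z\le\sum_i\Big(\deg\big((K_X+\Sigma)|_{G_i}\big)-\deg K_{G_i^\nu}\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
In (1) and (2), the natural maps are isomorphisms at the generic point of $G$, and the quotient in (2) is torsion-free on $G$.

For (3), let $\pi\colon X'\to X$ be the normalized blow-up of the fractional ideal $\cO_X(D)$, and let $D'$ be the resulting $\pi$-ample Cartier divisor. Then $\deg(D|_{G_i})=D'\cdot G_i'\cdot L^{n-2}$ for the strict transforms $G_i'$. Also $D'\cdot E\cdot L^{n-2}\ge0$ for each exceptional prime divisor $E$, because $E\cdot L^{n-2}$ is represented by curves in fibres of $\pi$. Now intersect $\pi^*\sum e_iG_i$ with $D'\cdot L^{n-2}$.

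For (4) we may work at points of codimension at most two in $X$, where $X$ is Cohen--Macaulay. There $\omega_\Sigma=\omega_X(\Sigma)/\omega_X$, so
\[
\nu_*\omega_{\Sigma^\nu}\subset\omega_\Sigma\subset\bigoplus_i\nu_*\cO\big((K_X+\Sigma)|_{G_i}\big).
\]
By duality, the first inclusion has colength $\delta_z$ at $z$. Both assertions follow.
\end{proof}

\subsection{Sections of bounded degree}\label{sec:sections}

\begin{Pn}\label{adjoint}
There is an integer $\gamma_n$, depending only on $n$, with the following property. For every integer $a\ge\max\{\gamma_n,\deg K_X/L^n\}$, the system $|K_X+(2a+1)L|$ is birational, and
\[
h^0(K_X+tL)\ge(t-a)^nL^n/n!\qquad\text{for all } t>a.
\]
In particular, $\deg K_X\ge-(\gamma_n+1)L^n$.
\end{Pn}

\begin{proof}
Each assertion, for a given $t$, can be checked on a general closed fibre of a model over a finitely generated $\mathbb Z$-algebra. So assume $\operatorname{char}k=p$. Let $\epsilon$ be the supremum, over smooth closed points $x$, of the Seshadri constants $\epsilon(L,x)=\inf_{C\ni x}(L\cdot C)/\operatorname{mult}_xC$.

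\emph{Step 1: the conclusions hold if $a>n/\epsilon$.} We begin as in \cite{MS14}. Choose $x$ with $a\epsilon(L,x)>n$, and let $\cF$ be $\cO_X$ or $\omega_X$. By Serre vanishing on the blow-up of $x$, the sections of $\cF(aqL)$ surject onto $\cF/\fm_x^{nq}\cF$ for $q\gg0$. Since $\fm_x^{nq}\subset\fm_x^{[q]}$, they generate $F^e_*(\cF(aqL))$ at $x$. Put $K=k(X)$. We obtain $K^q$-bases
\[
f_1,\dots,f_{q^n}\in H^0(aqL),\qquad w_1,\dots,w_{q^n}\in H^0(K_X+aqL)
\]
of the rational functions and the rational $n$-forms. The semilinear map $f\mapsto(C^e(fw_j))_j$ embeds $H^0((t-a)qL)$ in $H^0(K_X+tL)^{\oplus q^n}$. Letting $q\to\infty$ gives the inequality.

For $g\in H^0(qL)$, the matrix $M(g)=(C^e(gf_iw_j))$ has entries in $H^0(K_X+(2a+1)L)$. Let $K'\subset K$ be the field generated by ratios of elements of this space. For $g'\neq0$, the matrix $M(g)M(g')^{-1}$ represents multiplication by $g/g'$ on $F^e_*K$, and its entries lie in $K'$. These ratios $g/g'$ generate $K$, so multiplication by every element of $K$ has a matrix over $K'$. The matrix of $h^q$ is the scalar $h$. Hence $K'=K$.

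\emph{Step 2: a bound for $a_0=\lfloor n/\epsilon\rfloor+1$.} Suppose that $a_0\ge\max\{2,\deg K_X/L^n\}$. We bound $a_0$ in terms of $n$. Let $N$ be the moving part of $|K_X+2a_0L|$, and put $V=H^0(N)$ and $t=4na_0$. Since $\deg N\le3a_0L^n$, Lemma~\ref{systems}(2) gives a nonzero $u\in H^0(r(tL-N))$ for some $r>0$. Let $X^\circ$ be the smooth locus minus the zeros of $u$.

As $\epsilon\le2n/a_0$, each closed point $x\in X^\circ$ lies on a curve $C_x$ with $tL\cdot C_x<16n^2\operatorname{mult}_xC_x$. If $f\in V$ vanishes to order $16n^2$ at $x$, then $uf^r\in H^0(rtL)$ vanishes on $C_x$. So the space $V_x\subset V$ of sections vanishing on $C_x\cap X^\circ$ has codimension at most $(16n^2)^n$. Choose a minimal set $x_1,\dots,x_\ell$ with $\bigcap V_{x_i}=0$. Then $\dim V\le\ell(16n^2)^n$. We claim that
\[
\ell\le n(2t)^{n-1}L^n.
\]

We may assume $\ell\ge2$. By minimality there are $g_i\in\bigcap_{j\ne i}V_{x_j}$ with $g_i\notin V_{x_i}$. Let $G_i$ be a component of the common zero locus of $V_{x_i}$ in $X^\circ$ that contains $C_{x_i}\cap X^\circ$. Then $g_i$ vanishes on $G_j$ exactly when $j\ne i$. Hence the $G_i$ are distinct positive-dimensional components of the zero locus of $\Lambda=\sum g_iV_{x_i}$. Their closures are components of the base locus of the subsystem of $|2rtL|$ spanned by the $u^2f^r$ with $f\in\Lambda$, and each member vanishes to order at least $r$ along them.

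Intersect $h$ general members successively, discarding the components inside the base locus before each new intersection. The resulting cycle has degree at most $(2rt)^hL^n$. It contains each $\overline{G_i}$ of codimension $h$ with multiplicity at least $r^h$. So there are at most $(2t)^hL^n$ of these, and summing over $h\le n-1$ proves the claim.

Step 1 gives $\dim V\ge a_0^nL^n/n!$. Therefore $a_0\le\gamma_n:=n\cdot n!\,(16n^2)^n(8n)^{n-1}$.

Finally, if $\deg K_X\le0$, we may take $a=\gamma_n$ and get $K_X+(\gamma_n+1)L\succeq0$. This proves the last assertion.
\end{proof}

\begin{Pn}\label{birational}
Fix $n\ge2$. Suppose that $L^n$ is bounded and $\deg K_X$ is bounded above.
\begin{enumerate}
\item There is a bounded $m_1\ge1$ such that $|mL|$ is birational and $K_X\preceq mL$ for all $m\ge m_1$.
\item Let $b,j\ge1$ be bounded, let $D\in|bL|$, and put $\Sigma=D_\red$. Then $\sum_z\delta_z\deg z$ is bounded. For each component $G$ of $\Sigma$, the divisors $K_{G^\nu}$ and $(j(\Sigma-G))|_G$ have bounded degree.
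\end{enumerate}
\end{Pn}

\begin{proof}
Put $\gamma=\gamma_{n-1}+1$. Then $\deg K_{G^\nu}\ge-\gamma\deg G$ for every prime divisor $G$.

(1) Take a bounded $a$ as in Proposition~\ref{adjoint}, choose $A\in|K_X+(2a+1)L|$, and put $N=A+A_\red$. By Lemma~\ref{restrict}(1) and (4), $\deg(N|_G)\ge-\gamma\deg G$ for each component $G$ of $A$.

Fix $X$ and $t$ for the moment, and let $m\to\infty$. Pass from $mtL$ to $m(tL-N)$ by removing one prime divisor at a time. There are at most $m\deg N$ steps. Each starts from a divisor $B=mtL-iN-N'$ with $0\le i<m$ and $0\le N'\le N$, and Lemma~\ref{restrict}(1) gives $\deg(B|_G)\le m(t+\gamma)\deg N+O(1)$. By Lemmas~\ref{restrict}(2) and \ref{systems}(1),
\[
h^0(m(tL-N))\ge\Big(\frac{t^nL^n}{n!}-(\deg N)^n(t+\gamma)^{n-1}\Big)m^n+O(m^{n-1}).
\]
Thus $tL-N$ is big for some bounded $t$.

Now Lemma~\ref{systems}(3) applies to each component of $A$. Removing $2A$ from $mL+A$ and using Proposition~\ref{adjoint}, we get, for all $m\ge1$,
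\[
h^0(mL-A)\ge\frac{m^nL^n}{n!}-2\deg A\,\big(t(mL^n+\deg A)^{n-1}+n\big).
\]
So $A\preceq mL$ for all $m$ beyond a bounded threshold. This proves (1).

(2) By Lemma~\ref{restrict}(1) and (4),
\[
\deg\big((j(K_X+\Sigma))|_G\big)\ge j\deg K_{G^\nu}+\deg\big((j(\Sigma-G))|_G\big).
\]
Both terms on the right are bounded below. By Lemma~\ref{restrict}(3), the sum of the left sides, weighted by the multiplicities of $D$, is bounded above. So all these numbers are bounded. The case $j=1$ and Lemma~\ref{restrict}(4) bound $\sum\delta_z\deg z$.
\end{proof}

\section{Proof of Main Theorem}

We prove the Main Theorem in the following form.

\begin{thm}\label{main}
Let $(X,L)$ be a sequence of polarized schemes of fixed dimension $n\ge1$.
\begin{enumerate}
\item[(a)] If $X$ is a normal variety, $L^n$ is bounded and $\deg K_X$ is bounded above, then $(X,L)$ is bounded.
\item[(b)] If $X$ is reduced and equidimensional and $P_{\cO_X}$ has bounded coefficients, then there is a bounded $m_0$ such that $L^{\otimes m}$ is very ample and has no higher cohomology for $m\ge m_0$.
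\end{enumerate}
\end{thm}

To deduce the Main Theorem, suppose that no $m_0$ works for one of its classes. A sequence of members whose least admissible $m_0$ tends to infinity then contradicts Theorem~\ref{main}. Countably many fields of one characteristic embed in a common algebraically closed field, so $m_0$ depends only on the characteristic. Given $m_0$, Lemma~\ref{systems}(1) shows that only finitely many Hilbert polynomials occur in (a). In both cases, Hilbert schemes then parametrize $X$, embedded by $L^{\otimes m_0}$, and Quot schemes parametrize $L^{\otimes(m_0+1)}$. So both classes are bounded families.

\subsection{Dominated sheaves}

\begin{dfn}
Let $(Y,L)$ be a sequence of polarized schemes, not assumed to be bounded. A coherent sheaf $\cF$ on $Y$ is
\begin{itemize}
\item \emph{basic} if $\cF=\rho_*\cG$, where $\rho\colon W\to Y$ is finite, $(W,\rho^*L)$ is bounded, and $\cG$ is a bounded sheaf on $W$;
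\item \emph{dominated} if it has a filtration of bounded length whose quotients embed in basic sheaves;
\item \emph{$r$-bounded} if $\lambda_j(\cF)$ is bounded for all $j\ge r$.
\end{itemize}
\end{dfn}

Subsheaves of dominated sheaves are dominated. The next result is proved in Section~\ref{sec:dominated}.

\begin{Pn}\label{dominated}
Assume Theorem~\ref{main}(a) in dimensions at most $\dim Y$. Let $\cO_Y$ and $\cF$ be dominated and $r$-bounded.
\begin{enumerate}
\item If $r\ge1$, then $\lambda_{r-1}(\cF)$ is bounded above.
\item If $r=0$, there is a bounded $m_0$ with $H^i(Y,\cF\otimes L^{\otimes m})=0$ for $i>0$ and $m\ge m_0$.
\end{enumerate}
\end{Pn}

\begin{proof}[Proof of Theorem~\ref{main}]
We prove (a) by induction on $n$. Smooth curves of bounded genus and degree are bounded, so let $n\ge2$. Take $m_1$ from Proposition~\ref{birational}, and fix an injection $u\colon\omega_X\to L^{\otimes m_1}$.

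It suffices to find a bounded $m$ such that $|mL|$ has no base points. Indeed, we may then take $m\ge m_1$, so that $X$ is the normalization of a variety of bounded degree in a bounded projective space. Thus $(X,L^{\otimes m})$ is bounded. Since $|(m+1)L|$ is nonempty, (B2) shows that $(X,L)$ is bounded.

In both cases below we choose a section $c$ of $L^{\otimes b}$ with $b$ bounded, and put $D=\operatorname{div}(c)$ and $\Sigma=D_\red$. By Proposition~\ref{birational}(2) and induction, $\Sigma^\nu$ is bounded. It remains to find sections of bounded degree on $X$ with no common zero on $D$.

\medskip
\emph{Positive characteristic.} Let $S$ be the section ring, a normal domain of dimension $n+1$. We first construct a test element of Jacobian type. Choose $m\in\{m_1,m_1+1\}$ prime to $p$. As $|mL|$ is birational, there are $z_0,\dots,z_n\in S_m$ with $\theta=dz_0\wedge\dots\wedge dz_n\ne0$ in $\omega_S=\bigoplus_iH^0(K_X+iL)$. Put $c=u(\theta)$, which has bounded degree. We claim that
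\begin{equation}\label{test}
cJ^*\subset J\quad\text{for every ideal }J\subset S.
\end{equation}
Suppose $gf^q\in J^{[q]}$ for $q\gg0$, with $g\ne0$. Since $g$ is algebraic over $k(z)$, we may replace it by a nonzero multiple in $k[z]$. By \eqref{cartier}, for $q\gg0$ there is a scalar multiple $h$ of a monomial with $C^e(gh\theta)=\theta$. Then $f\theta=C^e(gf^qh\theta)\in J\omega_S$, and applying $u$ proves \eqref{test}.

Next we show that sections extend. Let $U\subset X$ be open with complement of codimension at least three, and let $s$ be a section of $L^{\otimes i}$ on the scheme $2D\cap U$. Choose homogeneous $y_1,y_2$ vanishing on $X\setminus U$ such that $c,y_1,y_2$ are part of a system of parameters. As $S$ is normal, each $y_j$ is a nonzerodivisor modulo $c$ and modulo $c^2$. After replacing the $y_j$ by powers, we can write $s=f_j/y_j$ where $y_j\ne0$. Then $y_2f_1-y_1f_2\in c^2S$. By colon capturing and \eqref{test},
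\[
cf_1=c^2g+y_1h
\]
for some homogeneous $g,h\in S$. It follows that $h=cf$ with $f\in S_i$, and that $f_1\equiv y_1f\pmod c$. Thus $f$ agrees with $s$ on a dense open subset of $D$.

Finally we produce such sections $s$. Let $\Gamma\subset\Sigma^\nu\times_X\Sigma^\nu$ be the closure of the fibres over the points $z$ with $\delta_z>0$. The fibre of $\nu$ over $z$ has length at most $\delta_z+1$. So $\Gamma$ is bounded in $\Sigma^\nu\times\Sigma^\nu$, by Proposition~\ref{birational}(2) and (B2). Lemma~\ref{glue} below gives sections on $\Sigma^\nu$ of bounded degree, with no common zero, that take equal values at the two points of each pair in $\Gamma$.

Let $s$ be one of them. Trivialize $L$ at a point $z$ as above, and put $A=\cO_{\Sigma,z}$. Since $s$ is constant on the geometric fibre over $z$, some $p$-power of $s$ is congruent to an element of $A$ modulo the Jacobson radical of the normalization. A power of this radical lies in $A$, so $s^{p^i}\in A$ for $i\gg0$. The chain
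\[
A[s]\supset A[s^p]\supset A[s^{p^2}]\supset\cdots
\]
is constant as soon as two consecutive terms agree. Hence it reaches $A$ in at most $\delta_z$ steps.

A bounded $p$-power of $s$ is therefore a section on $\Sigma\cap U$, for some $U$ as above. A bounded power of the nilradical of $\cO_{2D}$ is zero. So, after taking a further bounded $p$-power, local lifts glue to a section on $2D\cap U$. By the preceding extension argument, this power of $s$ is the pullback of an element of $S$. The elements so obtained have no common zero on $D$, as required.

\medskip
\emph{Characteristic zero.} Let $\cK\subset\omega_X$ be the pushforward of the canonical sheaf of a resolution. By Grauert--Riemenschneider and Kawamata--Viehweg vanishing \cite[Section 4.3]{Laz04}, $\cK\otimes L^{\otimes m}$ has no higher cohomology for $m\ge1$. So $P_\cK(1),\dots,P_\cK(n+1)$ are bounded, by Lemma~\ref{systems}(1), and they are not all zero. Thus $P_\cK$ is bounded, and there is a nonzero section $w$ of $\cK\otimes L^{\otimes t}$ with $1\le t\le n+1$. Put $c=u(w)$, of degree $b=m_1+t$. The image $I\subset\cO_X$ of $\cK\otimes L^{\otimes(-m_1-b)}$ under $c\cdot u$ satisfies
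\[
\cO_X(-2D)\subset I\subset\cO_X(-D).
\]
Moreover, $P_I$ is bounded, and $H^1(I\otimes L^{\otimes m})=0$ for $m>m_1+b$.

Let $Y$ be the scheme $2D$. We claim that $\cO_Y$ is dominated. It is filtered by boundedly many sheaves $\cO_X(-D')/\cO_X(-D'-G)$ with $0\le D'\le 2D$. Each embeds in $\nu_*\cO(M)$, where $M=(-D')|_G$. Let $e,e'$ be the multiplicities of $G$ in $D,D'$. The divisor $e'D-eD'$ does not involve $G$, and it is at most $j(\Sigma-G)$ for a bounded $j$. By Lemma~\ref{restrict}(1),
\[
eM\preceq(j(\Sigma-G))|_G-e'bL.
\]
The first term on the right is effective of bounded degree on the bounded variety $G^\nu$. Hence $N=b'L-M$ is $\QQ$-linearly equivalent to an effective divisor for a bounded $b'$.

On a suitable resolution $G'\to G^\nu$, choose an integral divisor $N'$ with pushforward $N$ such that $N'\sim_\QQ\Delta\ge0$, where $\Delta$ has simple normal crossing support. By Kawamata--Viehweg vanishing \cite[Section 9.1]{Laz04}, for $t\ge1$ the function $h^0(K_{G'}+N'-\lfloor\Delta\rfloor+tL)$ is a polynomial in $t$ of degree $n-1$. So $K_{G^\nu}+N+tL\succeq0$ for some $t\le n$. Since $G^\nu$ is bounded, $M\preceq b''L$ for a bounded $b''$. This proves the claim.

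We now show that $\cO_X$ is $1$-bounded. It is $n$-bounded. Suppose that it is $r$-bounded, with $r\ge2$. Since $P_{\cO_Y}(m)=P_{\cO_X}(m)-P_{\cO_X}(m-2b)$, the sheaf $\cO_Y$ is $(r-1)$-bounded. Its subsheaf $\cF=I/\cO_X(-2D)$ is $r$-bounded. Up to bounded terms,
\[
\lambda_{r-2}(\cO_Y)=2b\,\lambda_{r-1}(\cO_X),\qquad
\lambda_{r-1}(\cF)=-\lambda_{r-1}(\cO_X).
\]
Proposition~\ref{dominated} applies because $\dim Y=n-1$, and it bounds both left sides from above. So $\cO_X$ is $(r-1)$-bounded, and descending induction proves the assertion.

It follows that $\cO_Y$ is $0$-bounded. Apply Proposition~\ref{dominated}(2) to the ideals of closed points of $Y$. We find a bounded $m>m_1+b$ such that $L^{\otimes m}|_Y$ is globally generated. The restrictions of its sections to $V(I)\subset Y$ extend to $X$, and $V(I)\supset D$. This completes the proof of (a).

\medskip
For (b), let $X_i$ be the components of $X$. Their total degree is bounded, and
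\[
-\tfrac12\sum_i\deg K_{X_i^\nu}=\lambda_{n-1}(\nu_*\cO_{X^\nu})\ge\lambda_{n-1}(\cO_X).
\]
Each $\deg K_{X_i^\nu}$ is bounded below by Proposition~\ref{adjoint}, and hence is bounded. By (a), $X^\nu$ is bounded. So $\cO_X\subset\nu_*\cO_{X^\nu}$ is dominated. Now apply Proposition~\ref{dominated}(2) to $\cO_X$ and to the ideals of subschemes of length two. This gives the vanishing and the very ampleness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rings}]
Castelnuovo--Mumford regularity gives $S_{m_0}S_j=S_{m_0+j}$ for $j\ge(n+1)m_0$. So $S$ is generated in degrees less than $(n+2)m_0$, and its Veronese subring of order $(n+1)m_0$ is standard graded. If $S$ is normal and $F$-pure, a Frobenius splitting of $X$ gives a divisor in $|(1-p)K_X|$, as in \cite{Pan25}. Hence part (a) of the Main Theorem applies with $\xi=0$.
\end{proof}

\subsection{Gluing sections in positive characteristic}

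Here is the lemma that supplied the sections on $\Sigma^\nu$.

\begin{lem}\label{glue}
Let $\operatorname{char}k=p$, let $(X,L)$ be polarized, and let $\rho\colon W\to X$ be finite, with $(W,\rho^*L)$ reduced and bounded. Let $\Gamma\subset W\times_XW$ be a closed subset that is bounded in $W\times W$. Call $s\in H^0(W,L^{\otimes m})$ \emph{$\Gamma$-invariant} if $s(w)=s(w')$, in the fibre of $L^{\otimes m}$ at $\rho(w)$, for all closed points $(w,w')\in\Gamma$. Then, for some bounded $m\ge1$, the $\Gamma$-invariant sections have no common zero.
\end{lem}

\begin{proof}
We use induction on $r=\dim W$, starting with the empty scheme. By (B5), we may replace $W$ by $W^\nu$, and $\Gamma$ by the preimage of its union with the diagonal. So assume that $W$ is normal, and write $W=W_0\sqcup W_1$, where $W_0$ is the union of the $r$-dimensional components.

Let $Z$ be the normalization of $\rho(W_0)$, and let $\sigma\colon W_0\to Z$ be the induced map. Its degree over each component of $Z$ is at most $\deg W_0$. Since $Z$ is normal, $\sigma$ is universally open. Hence $\Gamma_0=(W_0\times_ZW_0)_\red$ has pure dimension $r$. Its degree is at most $2^r(\deg W_0)^2$, so it is bounded.

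The components of $\Gamma$ not contained in $\Gamma_0$ have dimension less than $r$. Take the union of $W_1$ with both projections of these components, and saturate it under $\Gamma_0$. This gives a bounded reduced subscheme $W'\subset W$ of dimension less than $r$. Apply the induction hypothesis to $W'$ and $\Gamma'=(\Gamma\cup\Gamma_0)\cap(W'\times W')$. After replacing the resulting $m$ by a bounded multiple, we may assume that $I_{W'}\otimes L^{\otimes m}$ is globally generated and has no $H^1$.

Let $w\in W$ be a closed point. There is a section $s\in H^0(W,L^{\otimes m})$ such that $s|_{W'}$ is $\Gamma'$-invariant and $s$ is nonzero at $w$ and, if $w\in W_0$, along its whole $\sigma$-fibre. For $w\in W'$, extend an invariant section from $W'$. Otherwise, take a general section vanishing on $W'$.

Let $N$ be a bounded common multiple of the degrees of $\sigma$. Define $s'=\sigma^*\operatorname{Nm}_\sigma(s)^{N/\deg\sigma}$ on $W_0$, and $s'=s^N$ on $W_1$. The value of the norm at a point of $Z$ is a product of $\deg\sigma$ values of $s$ in its fibre. Therefore $s'(w)\ne0$, and $s'=s^N$ on $W'$. So $s'$ is invariant under both $\Gamma_0$ and $\Gamma'$, and hence under $\Gamma$.
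\end{proof}

\subsection{Hilbert coefficients of dominated sheaves}\label{sec:dominated}

It remains to prove Proposition~\ref{dominated}. We start with the second Hilbert coefficient.

\begin{lem}\label{slope}
If $r\ge1$ and $\cF$ is dominated of dimension at most $r$, then $\lambda_{r-1}(\cF)$ is bounded above.
\end{lem}

\begin{proof}
By (B4), we may assume $0\ne\cF\subset\rho_*L^{\otimes b}$, where $W$ is a bounded normal variety. Then $\dim W=\dim\cF$. If $\dim W<r$, we have $\lambda_{r-1}(\cF)\le\deg W$.

Suppose $\dim W=r$. Put $Z=\rho(W)$, and let $\sigma\colon W\to Z^\nu$ be the induced map, which has bounded degree. Replacing $\cF$ by the $\cO_{Z^\nu}$-module that it generates does not decrease $\lambda_{r-1}$. Norms of sections on $W$ show that a bounded power of $L$ is globally generated on $Z^\nu$. This gives a finite map $\varphi\colon Z^\nu\to\PP^r$. The composite $\varphi\sigma$ is bounded by (B2), so (B1) gives $\varphi_*\cF\subset\cO_{\PP^r}(b')^{\oplus N}$ with $b',N$ bounded. Thus $\varphi_*\cF$ is filtered by at most $N$ nonzero subsheaves of $\cO_{\PP^r}(b')$. For each of these, $\lambda_{r-1}$ is at most $\lambda_{r-1}(\cO_{\PP^r}(b'))$.
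\end{proof}

\begin{proof}[Proof of Proposition~\ref{dominated}]
Assuming that $\cO_Y$ is dominated and $r$-bounded, we prove two statements by descending induction on $r$.
\begin{enumerate}
\item[$(G_r)$] Every basic sheaf needs only boundedly many generators at points of $Y$ of dimension at least $r$.
\item[$(F_r)$] Every dominated $r$-bounded sheaf has a filtration of bounded length in which each quotient either is dominated of dimension at most $r$, or embeds in a basic sheaf with cokernel of dimension less than $r$.
\end{enumerate}
For $r\ge1$, statement $(F_r)$ and Lemma~\ref{slope} imply part (1) of the proposition. In $(F_0)$ the quotients are zero-dimensional or basic, so part (2) follows from (B1).

Both statements are trivial for $r>\dim Y$. Assume them, and hence part (1), for all indices greater than $r$.

\medskip
\emph{Step 1. If an $r$-bounded sheaf has a filtration of bounded length with dominated quotients, then all the quotients are $r$-bounded.}

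Suppose that they are $j$-bounded, with $j>r$. Their coefficients $\lambda_{j-1}$ are bounded above by part (1), and have bounded sum. So they are $(j-1)$-bounded.

\medskip
\emph{Step 2. Let $\rho\colon W\to Y$ be finite, with $W$ a bounded variety of dimension greater than $r$, and put $Z=\rho(W)$. Then $\cO_Z$ is $r$-bounded and $Z^\nu$ is bounded.}

Both $I_Z\subset\cO_Y$ and $\cO_Z\subset\rho_*\cO_W$ are dominated, so Step 1 gives the first assertion. With $j=\dim Z$, it follows that $\deg Z$ is bounded and that $-\frac12\deg K_{Z^\nu}\ge\lambda_{j-1}(\cO_Z)$ is bounded below. Now apply Theorem~\ref{main}(a).

If $W$ is normal, (B2) also shows that $W\to Z^\nu$ is bounded.

\medskip
\emph{Step 3. Let $Z\subset Y$ be a subvariety with $Z^\nu$ bounded, and let $0\ne\cF\subset\nu_*L^{\otimes b}$ be $r$-bounded, with $b$ bounded. Suppose that $r\le j\le\dim Z$ and that $(G_j)$ holds. Then there is a nonzero bounded subsheaf $\cG\subset L^{\otimes b}$ on $Z^\nu$ such that
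\[
Q=\nu_*\cG/(\cF\cap\nu_*\cG)
\]
has dimension less than $j$. Moreover, $Q$ and $\cF/(\cF\cap\nu_*\cG)$ are $r$-bounded.}

The last assertion holds for every bounded $\cG$. Indeed, $\cF/(\cF\cap\nu_*\cG)$ embeds in the basic sheaf $\nu_*(L^{\otimes b}/\cG)$, so Step 1 applies to $\cF\cap\nu_*\cG\subset\cF$.

We construct $\cG$ by descending induction on $j$. For $j=\dim Z$, take $\cG=L^{\otimes b}$. Suppose that we have $\cG$ with $\dim Q\le j$. Since $\lambda_j(Q)$ is bounded, the $j$-dimensional points $y$ of its support have bounded total degree, and the lengths of the $Q_y$ are bounded. By $(G_j)$, so are the lengths of the fibres $\nu^{-1}(y)$. Let $\ell$ bound all these lengths.

The reduced closure $T\subset Z^\nu$ of these fibres has bounded degree, so it is bounded. Over each $y$ we have $I_T^\ell\subset\fm_y\cO_{Z^\nu}$ and $\fm_y^\ell Q_y=0$. Hence the image of $\nu_*(I_T^{\ell^2}\cG)$ in $Q$ has dimension less than $j$. We replace $\cG$ by $I_T^{\ell^2}\cG$.

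\medskip
\emph{Step 4. Proof of $(G_r)$.} We use induction on the dimension of the basic sheaf. By (B4) and (B1), it suffices to treat $\rho_*\cO_W$ for a bounded normal variety $W$. By $(G_{r+1})$, we need only consider a point $y\in Z=\rho(W)$ of dimension $r$. If $\dim W=r$, the fibre over $y$ has length at most $\deg W$.

Otherwise, by Step 2 and (B1), we may assume that $W=Z^\nu$. Apply Step 3 to $\cF=\cO_Z$, with $b=0$ and $j=r+1$. We obtain a nonzero bounded ideal $\cG\subset\cO_W$ such that $\dim Q\le r$ and $\lambda_r(Q)$ is bounded. In the vector space $(\nu_*\cO_W)\otimes k(y)$, the image of $\cO_Z$ has dimension one. So the image of $\nu_*\cG$ has dimension at most $1+\operatorname{length}(Q_y)$, which is bounded. The quotient by this image is $\nu_*(\cO_W/\cG)\otimes k(y)$. Its dimension is bounded by induction, since $\nu_*(\cO_W/\cG)$ is a basic sheaf of smaller dimension.

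\medskip
\emph{Step 5. Proof of $(F_r)$.} We use induction on $\dim\cF$. By (B4) and Step 1, we may assume $0\ne\cF\subset\rho_*L^{\otimes b}$, with $W$ a bounded normal variety. If $\dim W\le r$, there is nothing to prove. Otherwise, Step 2 and (B1) embed $\rho_*L^{\otimes b}$ in $\nu_*(L^{\otimes b'})^{\oplus N}$, where $\nu$ is the normalization of $Z=\rho(W)$ and $b',N$ are bounded. Filtering again and using Step 1, we may assume that $W=Z^\nu$.

Since $(G_r)$ is now known, Step 3 applies with $j=r$. The subsheaf $\cF\cap\nu_*\cG$ embeds in the basic sheaf $\nu_*\cG$ with cokernel of dimension less than $r$. The quotient $\cF/(\cF\cap\nu_*\cG)$ is dominated, $r$-bounded and of smaller dimension than $\cF$, so it has the required filtration by induction. This proves $(F_r)$ and the proposition.
\end{proof}

\end{document}
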